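# Interval maps with critical points and singularities: mixing without recurrence conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study piecewise $C^2$ interval maps with finitely many critical points, discontinuities and points of infinite derivative. We show that, for topologically exact maps with no periodic critical or singular point, an induced Markov map with exponential tails exists if and only if the intervals of monotonicity of the iterates shrink exponentially. For two-sided critical points, we show that growth of the derivative along critical orbits gives superpolynomial or exponential mixing, with no condition on the recurrence of these orbits. Araújo, Luzzatto and Viana had conjectured that no such theorem exists. Examples mark the limits of these results. One of them answers negatively the Hofbauer–Raith problem on the density of periodic measures.

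## 1. Introduction

### 1.1 The maps

Let $I$ be a compact interval, normalized to have length 1 except in §6. Let $\mathcal C\subset I$ be finite and nonempty, and put $d(x)=\operatorname{dist}(x,\mathcal C)$. A *side* is a one-sided point $c=z^\pm$ of $I$ with $z\in\mathcal C$.

Throughout, $f:I\setminus\mathcal C\to I$ is $C^2$ with $Df\neq0$, and each side has an *order* $\ell_c>0$ such that
$$|Df(x)|\asymp d(x)^{\ell_c-1}\ \text{ near } c,\qquad |D^2f|\le K|Df|/d\ \text{ on } I\setminus\mathcal C.$$
A side is *critical* if $\ell_c>1$ and *singular* if $\ell_c<1$. Order 1 is allowed. This class contains those of [DHL, ALV, LM].

Put
$$c_1=\lim_{x\to c}f(x),\qquad c_{n+1}=f(c_n),\qquad D_n(c)=|Df^{n-1}(c_1)|,\qquad \ell_*=\max(1,\max_c\ell_c).$$
A hypothesis on $D_n(c)$ always includes the requirement that $c_n\notin\mathcal C$ for all $n$. We use the following terms.

- A side is *periodic* if an iterate maps small one-sided neighbourhoods of it onto one-sided neighbourhoods of it.
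- $f$ is *balanced* if, whenever one side of a point is critical, its other side has the same order. So critical points are two-sided, as usual. Jumps and asymmetric singularities are allowed.
- $f$ is *exact* if for every interval $J$ the set $I\setminus f^m(J)$ is finite for all large $m$.
- An *$n$-cylinder* is a component of the domain of $f^n$. We write $s_n$ for the greatest length of an $n$-cylinder.
- An *acip* is an absolutely continuous invariant probability measure.

### 1.2 Previous results

For $C^3$ multimodal maps with non-flat critical points the theory is essentially complete. If all periodic orbits are repelling and $D_n(c)\to\infty$, there is an acip [BRSS], and it mixes superpolynomially up to a period [RS]. Exponential mixing was characterized by Nowicki and Sands [NS] and Rivera-Letelier [R]. For exact maps it is equivalent to exponential shrinking of pull-backs, and to uniform positivity of Lyapunov exponents. These proofs use the Koebe principle, which is not available in the class above.

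With both critical points and singularities, the known theorems based on critical orbits all restrict the recurrence of these orbits.

- Díaz-Ordaz, Holland and Luzzatto [DHL] obtain an induced Markov map with exponential tails. They assume that $D_n(c)$ grows exponentially and that $d(c_n)\ge\delta e^{-\alpha n}$ with $\alpha$ small. They ask what happens under weaker conditions.
- Araújo, Luzzatto and Viana [ALV] obtain acips when, for every critical side,
$$\sum_n \frac{n\,|\log d(c_n)|}{d(c_n)\,D_n(c)^{1/(2\ell_c-1)}}<\infty. \tag{1}$$
They conjecture "that it is not possible to obtain a general result on the existence of acip's in the presence of both critical points and singularities by assuming only conditions on the derivative growth of critical points."
- Luzzatto and Melbourne [LM] prove exponential mixing when $d(c_n)D_n(c)^{1/(2\ell_c-1)}$ grows exponentially. Their criterion for superpolynomial mixing requires a recurrence condition and superpolynomial growth of $D_n(c)$.

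For discontinuous maps with negative Schwarzian derivative and no singular sides, see Cui [C].

The standing hypothesis of [ALV, LM] is expansion away from $\mathcal C$:

**(E)** There is $\kappa>0$, and for each $\delta>0$ there are $C_\delta,\lambda_\delta>0$, with the following property. If $d(f^jx)>\delta$ for $0\le j<n$, then

- (E1) $|Df^n(x)|\ge C_\delta e^{\lambda_\delta n}$;
- (E2) $|Df^n(x)|\ge\kappa$ if moreover $d(f^nx)\le\delta$.

We mostly need only a qualitative consequence of it:

**(N)** If the orbit of $x$ never meets $\mathcal C$, then $\sup_n|Df^n(x)|\,d(f^nx)^{-\varepsilon}=\infty$ for every $\varepsilon>0$.

To see that (E) implies (N), use (E1) if the orbit stays away from $\mathcal C$, and use (E2) with $\delta\to0$ otherwise. Condition (N) also holds whenever no infinite orbit has bounded derivative.

### 1.3 Results

An *induced Markov map* consists of an interval $Y$, a partition $\mathcal Q$ of $Y$ (mod 0) into intervals, and times $R(\omega)\ge1$. We require that $F=f^{R}$ maps each $\omega\in\mathcal Q$ diffeomorphically onto $Y$, that $\inf|DF|>1$, and that
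$$\Big|\log\frac{DF(x)}{DF(y)}\Big|+|f^jx-f^jy|\le C|Fx-Fy|\qquad(x,y\in\omega,\ 0\le j\le R(\omega)). \tag{2}$$

We use the following theorem of Young [Y]. Suppose $R$ is integrable and let $q=\gcd R$. Then $f^q$ has a mixing acip $\nu$ whose density is bounded below on $Y$, and $\frac1q\sum_{i<q}f^i_*\nu$ is an ergodic acip for $f$. If $|\{R>n\}|$ decays superpolynomially, or exponentially, then so do the correlations of $(f^q,\nu)$ between Hölder and bounded observables. In both cases the central limit theorem holds for Hölder observables.

Say that $f$ has **property (T)** if it has finitely many induced Markov maps such that almost every orbit enters one of their bases, and $\sum_{\omega\in\mathcal Q}|\omega|^\alpha<\infty$ for each of them, for some $\alpha<1$. An element with $R(\omega)>n$ lies in an $n$-cylinder, so (T) gives
$$|\{R>n\}|\le C s_n^{1-\alpha}. \tag{3}$$

**Theorem A.** *Suppose that no side is periodic. If $s_n$ decays exponentially, then $f$ has property (T). If $f$ is also exact, the following are equivalent.*

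1. *$s_n$ decays exponentially.*
2. *$f$ has an induced Markov map with exponential tails.*
3. *$f$ has an acip $\mu$, with density bounded below on some interval, such that for some $C,\lambda>0$ and all bounded $\varphi$ and Lipschitz $\psi$,*
$$\Big|\int\varphi\circ f^n\,\psi\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-\lambda n}\|\varphi\|_\infty\|\psi\|_{\rm Lip}.$$

This characterizes the conclusion of [DHL]. It assumes nothing about derivative growth, recurrence, or expansion away from $\mathcal C$.

For the next theorem, fix $\zeta\in(0,1]$ such that $\ell_c<\ell_*^{-\zeta}$ for every singular side. Every small enough $\zeta$ has this property.

**Theorem B.** *Assume one of the following.*

- **(a)** *$f$ is balanced, satisfies (N), and $\sum_n D_n(c)^{-1/\ell_*}<\infty$ for every side with $\ell_c\ge1/\ell_*$.*
- **(b)** *$f$ is balanced, satisfies (E), and $\sum_n D_n(c)^{-\zeta/\ell_*}<\infty$ for every side with $\ell_c\ge1$.*
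- **(c)** *$f$ satisfies (N), and $\sum_n\big(D_n(c)\,d(c_n)^{\ell_c-1}\big)^{-1/\ell_c}<\infty$ for every side with $\ell_c\ge1$.*

*Then $f$ has property (T) and $s_n$ decays superpolynomially. Hence $f$ has finitely many ergodic acips, and their basins cover almost all of $I$. Up to a period, each of them mixes superpolynomially and satisfies the central limit theorem.*

*If the terms of the series decay exponentially, then so do $s_n$, the tails and the correlations.*

Part (b) is the kind of theorem that [ALV] conjectured to be impossible. Under their standing hypotheses, for balanced maps, only derivative growth at the critical points is needed. In particular, the Collet–Eckmann condition alone then gives exponential mixing.

Part (a) removes (E) as well. With quadratic critical points, for example, it asks nothing of singularities of order below $1/2$.

Condition (1) implies the summability in (c). So every map treated in [ALV] is superpolynomially mixing up to a period. Likewise, the exponential hypothesis of [LM] implies the exponential form of (c).

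The next theorem shows that the obstruction foreseen in [ALV] does appear once (E2) is dropped.

**Theorem C.** *Let $\ell>1>a>1/\ell$. There is a balanced map with one critical point, of order $\ell$, and one singular side, of order $a$, with the following properties. It satisfies (N) and (E1), $D_n(c)\asymp3^n$ for every non-singular side, and it has no acip.*

*There is also an unbalanced map satisfying (N) and (E1), with $D_n(c)\asymp 3^n$ for every side and no acip.*

So the threshold $1/\ell_*$ in (a) cannot be raised, balance cannot be dropped from (a), and (E2) cannot be dropped from (b).

Finally, in contrast with [NS, R], Lyapunov exponents cannot replace $s_n$ in Theorem A.

**Theorem D.** *There is an exact piecewise affine map of positive entropy that satisfies conditions 1–3 of Theorem A and has an ergodic invariant measure with negative Lyapunov exponent. This measure is not a weak limit of measures on periodic orbits.*

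Hofbauer and Raith [HR, Ra] asked whether periodic measures are dense among the invariant measures of every transitive piecewise monotonic map of positive entropy. The answer is yes for continuous maps, monotonic mod one maps and maps with two branches (see [Ra]). Ergodic measures of positive entropy can always be approximated [Ta]. Theorem D shows that the answer in general is no.

We do not settle whether $D_n(c)\to\infty$ alone suffices in Theorem B, a question raised in [LM].

**Methods.** We subdivide intervals to keep distortion bounded, in the spirit of Yomdin [Yo], and control $\sum|\omega|^\alpha$ over the pieces. Theorem B uses binding to critical orbits as in Benedicks–Carleson [BC], with a distortion sum of the type used by Tsujii [Ts]. We measure expansion in a singular metric and bind only until this metric has been expanded.

The symbols $\lesssim$, $\gtrsim$, $\asymp$ hide positive constants independent of the points, intervals and times involved.

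## 2. Distortion

Where $f^n$ is defined, put
$$A_n(x)=\sum_{j<n}\frac{|Df^j(x)|}{d(f^jx)},\qquad H_n(J)=\int_JA_n=\sum_{j<n}\int_{f^jJ}\frac{dy}{d(y)}.$$
Then $H_{n+k}(J)=H_n(J)+H_k(f^nJ)$. Call $(J,n)$ *good* if $f^n$ is defined on the interval $J$ and $H_n(J)\le1$. Set $K_1=e^{K+1}$ and $\theta=1/(2K_1^2)$.

**Lemma 1.**

1. *If $(J,n)$ is good, then $A_n$ and each $|Df^j|$, $j\le n$, vary by a factor at most $K_1$ on $J$.*
2. *If $f^n$ is defined at $x\in J$ and $|J|A_n(x)\le\theta$, then $f^n$ is defined on $J$ and $H_n(J)\le\frac12$.*
3. *Let $(\omega,n)$ be good. Let $P\subset f^n\omega$ be an interval with $|P|\le\theta|f^n\omega|$ and $H_k(P)\le\frac12$, and let $\omega'\subset\omega$ be its pull-back. Then $(\omega',n+k)$ is good.*

*Proof.* The function $d$ is 1-Lipschitz. So the derivatives of $\log|Df^j|$ and $\log A_n$ are at most $(K+1)A_n$ in absolute value. This gives 1.

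It also shows that $1/A_n$ is $(K+1)$-Lipschitz on each cylinder. In 2, we therefore have $A_n\le2A_n(x)$ on the part $J'$ of $J$ in the cylinder of $x$. So $H_n(J')\le2\theta\le\frac12$. Since $1/d$ is not integrable at $\mathcal C$, the closures of the intervals $f^jJ'$, $j<n$, avoid $\mathcal C$. Hence $J'=J$.

For 3, part 1 gives $H_n(\omega')\le K_1|\omega'|/|\omega|\le K_1^2\theta=\frac12$. ∎

Let $0<\tau\le\theta$ and $p\in\overline J$. Cut each component of $J\setminus\{p\}$, of length $L$ say, at the distances $L(1+\tau)^{-i}$, $i\ge1$, from $p$. We call the result the *$\tau$-partition of $J$ about $p$*. Its pieces $P$ satisfy
$$|P|=\tau\operatorname{dist}(P,p)\le\tau|J|,\qquad\sum_P|P|^{1/2}\le C_\tau|J|^{1/2},\qquad\max_P|P|\ge\tau|J|/4. \tag{4}$$

## 3. A criterion for property (T)

**Proposition 2.** *Suppose there is $\tau\in(0,\theta]$ such that for every $\Lambda>1$ there are $\eta,C>0$ and a rule with the following properties.*

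- *The rule assigns to each interval $J$ with $|J|<\eta$ a $\tau$-partition, and to each piece $P$ a time $k(P)\ge1$ with $H_{k(P)}(P)\le\frac12$.*
- *Let $P_1,\dots,P_m$ be any such pieces, and put $t_0=0$, $t_i=k(P_1)+\dots+k(P_i)$. If an interval $\omega$ satisfies $f^{t_{i-1}}\omega\subset P_i$ for $1\le i\le m$, then $|\omega|\le C\Lambda^{-m}$.*

*Then $f$ has property (T).*

It is essential that $\tau$ does not depend on $\Lambda$.

*Proof.* **Step 1: reaching a fixed scale.** Put $C_2=K_1^{1/2}C_\tau$ and take the rule for $\Lambda=(2C_2)^4$.

Given $J$ with $|J|<\eta$, start from the pair $(J,0)$. Stop a pair $(\omega,t)$ if $|f^t\omega|\ge\eta$. Otherwise its children are the pairs $(\omega',t+k(P))$, where $P$ is a piece of $f^t\omega$ and $\omega'\subset\omega$ is its pull-back.

All these pairs are good by Lemma 1(3). By (4), the children of $\omega$ satisfy $\sum|\omega'|^{1/2}\le C_2|\omega|^{1/2}$. Summing over generation $m$ gives
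$$\sum|\omega|^{3/4}\le C_2^m(C\Lambda^{-m})^{1/4}=C^{1/4}2^{-m}.$$
So the stopped intervals partition $J$ mod 0. They satisfy $\sum|\omega|^{3/4}\le B$, with $B$ independent of $J$.

**Step 2: landing on a grid.** Divide $I$ into *cells* of equal length $h$, where $2K_1h\le\theta\eta$. In particular $5h\le\eta$. Call an interval *standard* if its length lies in $[h,2h]$.

Apply Step 1 to a standard interval $J$. Cut each stopped image $f^t\omega$ into two standard end intervals and one or more cells, and pull these back to $J$. We call this a *move*. It partitions $J$ mod 0 into intervals $P$, with times $t\ge1$, such that $f^tP$ is standard and
$$H_t(P)\le K_1^2\,\frac{2h}{\eta}\le\frac12,\qquad |P|\le K_1\frac{2h}\eta|J|\le\theta|J|,\qquad\sum_P|P|^{3/4}\le B/h.$$
A proportion at least $h/K_1$ of $J$ is covered by pieces that are mapped onto cells.

Moves can be iterated. By Lemma 1(3), all the resulting pairs are good.

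**Step 3: full returns.** For cells $Q,Q'$, write $Q\to Q'$ if some piece of $Q$ is mapped onto $Q'$ after one or more moves. Every vertex of this finite graph has an outgoing edge. Choose one cell $Y_i$ in each terminal strongly connected component. Then every cell leads to some $Y_i$, and $Y_i$ leads to no $Y_j$ with $j\neq i$.

Start from a standard interval and iterate moves. Stop a piece as soon as a move maps it onto some $Y_i$. There are finitely many cells, so there is $N$ such that a fixed positive proportion of every standard interval is stopped within $N$ moves.

Group the moves into blocks of $N$. In each block an unstopped interval is divided into subintervals. By bounded distortion, their relative lengths $p_j$ satisfy
$$\sum_jp_j^{3/4}\le B',\qquad\sum_{j\text{ unstopped}}p_j\le1-b,$$
with uniform constants $B',b>0$. Put $\alpha=1-u/4$. For small $u>0$, Hölder's inequality gives
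$$\sum_{j\text{ unstopped}}p_j^\alpha\le(1-b)^{1-u}(B')^u<1 .$$
Also $\sum_jp_j^\alpha\le B'$. Summing a geometric series, we see that almost every point is stopped and that $\sum|\omega|^\alpha<\infty$ over the stopped intervals.

Starting from all the cells, this shows that almost every orbit enters $\bigcup Y_i$. Starting from $Y_i$, it gives a map $F=f^R$ whose branches are onto $Y_i$.

Each branch is good and has $|\omega|\le\theta h$. So $|DF|\ge1/(K_1\theta)>2$. For $x,y\in\omega$, Lemma 1(1) bounds both $H_R([x,y])$ and $|f^jx-f^jy|$ by $K_1^2|Fx-Fy|/h$. This gives (2). ∎

## 4. Proof of Theorem A

**Exponential shrinking implies (T).** Let $\mathcal C_N$ be the finite set where $f^N$ is undefined. We claim that there is $C_1\ge1$, independent of $N$, such that
$$\limsup_{x\to p}|x-p|\,A_N(x)<C_1\qquad(p\in\mathcal C_N). \tag{5}$$

Let $x\to p$ from one side. Then $x_j=f^jx$ tends to a point $p_j$ from a definite side. No side is periodic, so $p_j\in\mathcal C$ for at most $2\#\mathcal C$ values of $j$. The ratio
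$$|Df(x_j)|\,|x_j-p_j|\,/\,|x_{j+1}-p_{j+1}|$$
tends to 1 if $p_j\notin\mathcal C$. Otherwise it is eventually bounded by a constant $C\ge1$ depending only on $f$. Therefore
$$\limsup\frac{|x-p|\,|Df^j(x)|}{|x_j-p_j|}\le C^{2\#\mathcal C}.$$
Finally, $|x_j-p_j|/d(x_j)$ tends to 1 if $p_j\in\mathcal C$, and to 0 otherwise. Summing over $j<N$ proves (5).

The function $A_N$ is bounded outside any neighbourhood of $\mathcal C_N$. So there is $\eta=\eta(N)$ such that every interval $J$ with $|J|<\eta$ has a point $p\in\overline J$ with
$$A_N(x)\le C_1/|x-p|\quad\text{on }J\setminus\{p\}.$$
Indeed, if $J$ is close to a point of $\mathcal C_N$, take the point of $\overline J$ nearest to it. Otherwise take any point.

Suppose $s_n\le Ce^{-\lambda n}$, and put $\tau=\theta/C_1$. Given $\Lambda$, choose $N$ with $e^{\lambda N}\ge\Lambda$. Use the $\tau$-partition about $p$, with $k(P)=N$. Lemma 1(2) gives $H_N(P)\le\frac12$. An interval that follows $m$ pieces lies in an $mN$-cylinder, so it has length at most $C\Lambda^{-m}$. Proposition 2 gives (T).

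By (3), this also proves $1\Rightarrow2$. The other two implications do not use the hypothesis on periodic sides.

**$2\Rightarrow3$.** Let $\nu$ and $q$ be given by Young's theorem. The density of $\nu$ is positive on $Y$, and $f^{mq}(Y)$ has finite complement for large $m$. So $\nu$ is equivalent to Lebesgue measure. The measure $f_*\nu\ll\nu$ is $f^q$-invariant, so it equals $\nu$ by ergodicity. Exponential decay along multiples of $q$ extends to all times, on replacing $\varphi$ by $\varphi\circ f^i$ with $i<q$.

**$3\Rightarrow1$.** This follows the idea used in the smooth case [NS, RS]. With $a=\min(1,\min_c\ell_c)$, every measurable set $E$ satisfies
$$|f(E)|\lesssim\int_Ed^{\,a-1}\lesssim|E|^a.$$
Let the density of $\mu$ be bounded below on the interval $U$, and choose $m$ such that $I\setminus f^m(U)$ is finite. With $A=a^{-m}$, every interval $J$ satisfies
$$\mu(J)=\mu(f^{-m}J)\gtrsim|U\cap f^{-m}J|\gtrsim|J|^A.$$

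Split a longest $n$-cylinder into halves $Z'$ and $Z''$. Put $\psi=\operatorname{dist}(\cdot,\mathbb R\setminus Z')$ and $\varphi=1_{f^nZ''}$. Since $f^n$ is injective on the cylinder, $\psi\cdot\varphi\circ f^n=0$. On the other hand,
$$\int\psi\,d\mu\gtrsim s_n^{A+1},\qquad\int\varphi\,d\mu\ge\mu(Z'')\gtrsim s_n^A.$$
Hence $s_n^{2A+1}\lesssim e^{-\lambda n}$. ∎

## 5. Proof of Theorem B

### 5.1 A singular metric

We shall choose exponents $\beta_z\in(0,1)$ for $z\in\mathcal C$, and write $\beta_c=\beta_z$ for the sides of $z$. Put
$$\rho(x)=\max_{z\in\mathcal C}|x-z|^{\beta_z-1}\in[1,\infty],\qquad\sigma(x)=d(x)\rho(x)\le1,\qquad G_k(x)=|Df^k(x)|\frac{\rho(f^kx)}{\rho(x)}.$$
The function $\rho$ is integrable, and $G_k$ is multiplicative along orbits. If $z$ is a point of $\mathcal C$ nearest to $x$, then $\sigma(x)\asymp d(x)^{\beta_z}$.

Call a side *controlled* if the chosen hypothesis (a), (b) or (c) imposes summability on it, and *free* otherwise.

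Fix a controlled side $c$. Write $\ell=\ell_c$, $\beta=\beta_c$, $D_n=D_n(c)$ and $d_n=d(c_n)$. Let $z_n\in\mathcal C$ be nearest to $c_n$, and write $\beta_n=\beta_{z_n}$. For small $r>0$ define
$$a_n=\frac{r^\ell D_n}{d_n},\qquad m_n=\max(d_n,r^\ell D_n),\qquad\hat a_n=\min(a_n,1)=\frac{r^\ell D_n}{m_n},$$
$$X_n=\frac{m_n^{\beta_n}}{r^\beta},\qquad g_n=\hat a_nX_n .$$

Let $\theta_0\in(0,1)$ be a small constant. Say that $n\ge1$ is *bound* if $\sum_{1\le j<n}a_j\le\theta_0$. This sum equals $r^\ell A_{n-1}(c_1)$.

Let $n$ be bound, and let $y$ lie on the side $c$ with $r/2\le d(y)\le2r$. The interval between $c_1$ and $f(y)$ has length $\asymp r^\ell$. For small $\theta_0$, Lemma 1 applies to it and gives, for $1\le j\le n$,
$$|Df^j(y)|\asymp r^{\ell-1}D_j,\qquad|f^jy-c_j|\lesssim r^\ell D_j,\qquad A_n(y)\lesssim1/d(y). \tag{6}$$
The constants do not change when $\theta_0$ is decreased. In particular $|f^ny-z_n|\lesssim m_n$, so
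$$G_n(y)\gtrsim r^{\ell-1}D_n\,m_n^{\beta_n-1}/r^{\beta-1}=g_n. \tag{7}$$
This holds however close $f^ny$ or $c_n$ comes to $\mathcal C$.

**Lemma 3.** *The exponents $\beta_z$ and the constant $\theta_0$ can be chosen so that the following hold.*

- *Every free side has $\ell_c<\beta_c$.*
- *For every controlled side there are $\gamma\in(0,1)$ and positive numbers $\Gamma_n\lesssim D_n$ such that $\sum\Gamma_n^{-\chi}<\infty$, where $\chi=\gamma/(1-\gamma)$, and*
$$X_n\ge(\Gamma_n/\hat a_n)^\gamma\quad\text{for all small } r \text{ and all bound } n. \tag{8}$$

*In the exponential case, $\Gamma_n$ grows exponentially.*

*Proof.* It is enough to prove (8) up to a constant factor, which can be absorbed in $\Gamma_n$.

**Case (c).** Take all $\beta_z$ equal to one number $b<1$. Choose $b$ larger than every singular order, and such that $b/(\ell_c-b)\ge1/\ell_c$ whenever $\ell_c\ge1$. Put $\gamma=b/\ell$ and $\Gamma_n=D_nd_n^{\ell-1}$. Then
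$$m_n^\ell\ge m_nd_n^{\ell-1}=r^\ell\,\Gamma_n/\hat a_n,$$
which is (8).

**Cases (a) and (b).** In case (a), reset $\zeta=1$. In both cases the free sides are then exactly those with $\ell_c<\ell_*^{-\zeta}$. Choose $b<\ell_*^{-\zeta}$ larger than the order of every free side, and so close to $\ell_*^{-\zeta}$ that
$$\gamma:=\zeta b\,\ell_*^{\zeta-1}\quad\text{satisfies}\quad\gamma/(1-\gamma)\ge\zeta/\ell_* .$$
Let $w_z$ be the order of $z$ if $z$ is critical, and 1 otherwise. This is well defined because $f$ is balanced. Put
$$\beta_z=b\,w_z^\zeta,\qquad\Gamma_n=\min(D_n,D_{n+1}).$$

Let $w\ge\ell$ be the weight at $c$, and put $w'=w_{z_n}$ and $Q=\Gamma_n/\hat a_n\gtrsim1$. The number $D_nd_n^{w'-1}$ equals $D_n$ if $w'=1$, and is comparable to $D_{n+1}$ if $w'>1$. Hence
$$m_n^{w'}\ge m_nd_n^{w'-1}\gtrsim r^{w}Q. \tag{9}$$

If $w'\ge w$, raise (9) to the power $\beta_n/w'$. Since $w\beta_n/w'\le\beta$ and $\beta_n/w'\ge\gamma$, we obtain (8). When $\zeta=1$ these two inequalities hold for every $w'$, so case (a) is complete.

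It remains to treat $w'<w$ in case (b). We first show that
$$m_n\gtrsim r\quad\text{for bound } n. \tag{10}$$
Take $x$ on the side $c$ with $d(x)=r$. If $d(f^jx)>r/2$ for all $j\le n$, then $m_n\gtrsim d(f^nx)>r/2$ by (6).

Otherwise, let $j\le n$ be the first time with $d(f^jx)\le r/2$. By (E2) and (6), $r^\ell D_j\gtrsim r$. Then $d_j\le r/2+|f^jx-c_j|\lesssim r^\ell D_j$, so $a_j\gtrsim1$. For small $\theta_0$ this forces $j=n$, and (10) follows.

Now put $u=w/w'>1$ and $t=(u^\zeta-1)/(u-1)$. By concavity, $\zeta u^{\zeta-1}\le t\le1$. Combining (9) and (10),
$$m_n\gtrsim r^{1-t}\big(r^uQ^{1/w'}\big)^t=r^{u^\zeta}Q^{t/w'}.$$
Raise this to the power $\beta_n$. Since $\beta_nu^\zeta=\beta$ and $t\beta_n/w'\ge\zeta b\,w^{\zeta-1}\ge\gamma$, we obtain (8). ∎

Since $g_n=\hat a_nX_n$, inequality (8) can be written in either of the forms
$$\hat a_n\le g_n^{1+\chi}\,\Gamma_n^{-\chi},\qquad X_n\ge(\Gamma_n/g_n)^\chi. \tag{11}$$

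### 5.2 Expansion and property (T)

In the summable case put $\phi_n=1$. In the exponential case put $\phi_n=e^{\lambda n}$, with $\lambda>0$ so small that $\sum\phi_n^{1+\chi}\Gamma_n^{-\chi}<\infty$ for every controlled side.

**Lemma 4.** *There is $C_1\ge1$ such that for every $\Lambda>1$ there is $\delta>0$ with the following property. Each $x$ with $0<d(x)<\delta$ has a time $k=k(x)\ge1$ such that*
$$A_k(y)\le C_1/d(y),\qquad G_k(y)\ge\Lambda\phi_k$$
*for all $y$ on the same side as $x$ with $d(x)/2\le d(y)\le2d(x)$.*

*Proof.* Near a free side take $k=1$. There $A_1=1/d$, and $G_1(y)\gtrsim d(y)^{\ell_c-\beta_c}\to\infty$ as $y\to c$.

Near a controlled side put $r=d(x)$. Let $k$ be the first $n$ with $g_n\ge\Lambda'\phi_n$, where $\Lambda'$ is a multiple of $\Lambda$ that absorbs the constant in (7). By (6) and (7), it suffices to show that $k$ is finite and bound.

Choose $n_0$ with
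$$\sum_{n\ge n_0}(\Lambda'\phi_n)^{1+\chi}\Gamma_n^{-\chi}\le\theta_0/2.$$
Then choose $\delta$ so that $\sum_{n<n_0}a_n\le\theta_0/2$ for $r<\delta$.

If $n_0\le n<k$ and $n$ is bound, then (11) gives $\hat a_n\le(\Lambda'\phi_n)^{1+\chi}\Gamma_n^{-\chi}<1$. So $a_n=\hat a_n$ obeys the same bound. By induction, every $n\le k$ is bound.

Finally, $a_n\ge r^\ell D_n\to\infty$, so only finitely many $n$ are bound. Hence $k<\infty$. ∎

Put $\tau=\theta/C_1$. Given $\Lambda$, take $\delta$ from Lemma 4, small compared with the distances between points of $\mathcal C$. We define a rule as in Proposition 2.

*Far steps.* Every $x$ with $d(x)\ge\delta/2$ has a time $k$ with $G_k(x)>\Lambda$. If its orbit meets $\mathcal C$, take the first such time, when $G_k(x)=\infty$. Otherwise use (N) and $\rho\ge d^{-\varepsilon}$, where $\varepsilon=1-\max\beta_z$. The inequality $G_k>\Lambda$ persists near $x$, and $A_k$ is bounded near $x$.

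By compactness there are $N$ and $\eta>0$ with the following property. Every interval $J$ with $|J|<\eta$ that meets $\{d\ge\delta/2\}$ has a time $k\le N$ with $H_k(J)\le\frac12$ and $G_k\ge\Lambda$ on $J$. For such $J$, use any $\tau$-partition and this time.

*Near steps.* Any other $J$ lies within $\delta/2$ of a single $z\in\mathcal C$. Use the $\tau$-partition about the point of $\overline J$ nearest to $z$. Its pieces satisfy $|P|\le\tau\inf_Pd$. Put $k(P)=k(x_P)$, where $x_P$ is the midpoint of $P$. By Lemma 4, $H_{k(P)}(P)\le C_1\tau\le\frac12$, and $G_{k(P)}\ge\Lambda\phi_{k(P)}$ on $P$.

Write $\|J\|=\int_J\rho\ge|J|$. If $\omega$ follows $m$ pieces in total time $t$, then $G_t\ge\Lambda^m$ on $\omega$. So
$$\Lambda^m|\omega|\le\|f^t\omega\|\le\|I\|.$$
Proposition 2 now gives property (T). It remains to estimate $s_n$.

### 5.3 The time needed to grow

Each function $|x-z|^{\beta_z-1}$ has average over an interval at most a constant times its infimum there. Hence $\|J\|\lesssim|J|\inf_J\rho$. By (4), the longest piece $P$ of $J$ satisfies $\|P\|\ge b_0\|J\|$, with $b_0\in(0,1)$ independent of $\Lambda$.

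From now on fix $\Lambda=2/b_0$. Extend $k(x)$ to $\{d\ge\delta\}$ using the far times. Then $G_{k(x)}(x)\ge2$ for all $x\notin\mathcal C$.

**Lemma 5.** *In the summable case, $k(x)\le B_\varepsilon\,\sigma(x)^{-\varepsilon}$ for every $\varepsilon>0$.*

*Proof.* The function $k$ is bounded on each set $\{\sigma\ge\sigma_0\}$. Indeed, far times are at most $N$, and near a controlled side $\sum_{j<k}r^\ell D_j\le\theta_0$. Near free sides $k=1$.

Let $x$ be near a controlled side $c$, and write $r=d(x)$ and $k=k(x)$. For $n<k$ we have $a_n<1$, so $m_n=d_n$. Thus
$$X_n\asymp\sigma(c_n)/\sigma(x),\qquad g_n\asymp r^{\ell-\beta}D_n\rho(c_n),\qquad g_n<\Lambda'.$$
Moreover, $\min_{n<k}X_n\to\infty$ as $r\to0$. For large $n$ this follows from (11) and $\Gamma_n\to\infty$. For each fixed $n$ it follows from the definition of $X_n$.

We may assume $k>1$. Define $j_1=1$ and $j_{i+1}=j_i+k(c_{j_i})$, and let $q$ satisfy $j_q<k\le j_{q+1}$. The quantity $D_n\rho(c_n)$ at least doubles from $n=j_i$ to $n=j_{i+1}$. So $g_{j_{q-i}}\lesssim2^{-i}$. By (11),
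$$\sigma(c_{j_{q-i}})\ge\sigma(x)\max\big(M(r),\,b_12^{\chi i}\big)\qquad(0\le i<q),$$
where $b_1>0$ is constant and $M(r)\to\infty$ as $r\to0$.

Choose $\sigma_0$ so small that $\sigma(x)<\sigma_0$ implies $r<\delta$, $M(r)\ge2$ and
$$\sum_{i\ge0}\max\big(M(r),b_12^{\chi i}\big)^{-\varepsilon}\le\tfrac12 .$$
Choose $B_\varepsilon\ge2$ so that the lemma holds on $\{\sigma\ge\sigma_0\}$. Suppose it holds on $\{\sigma\ge2^{-p}\sigma_0\}$, and let $2^{-p-1}\sigma_0\le\sigma(x)<\sigma_0$. Then
$$k(x)\le1+\sum_{i=1}^qk(c_{j_i})\le1+\tfrac12B_\varepsilon\sigma(x)^{-\varepsilon}\le B_\varepsilon\sigma(x)^{-\varepsilon}.$$
Induction on $p$ completes the proof. ∎

Given an interval $J_0=J$, define $J_{i+1}=f^{k_i}(P_i)$ as long as $|J_i|<\eta$. Here $P_i$ is a longest piece of $J_i$ and $k_i=k(P_i)$. At every step $\|J_{i+1}\|\ge2\|J_i\|$, and at near steps $\|J_{i+1}\|\ge2\phi_{k_i}\|J_i\|$. So the process stops after $O(\log(2/|J|))$ steps, at an interval of length at least $\eta$.

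Let $t(J)=\sum k_i$ be the total time. Each far step contributes at most $N$. At near steps, $\sigma(x_{P_i})\gtrsim\|P_i\|\gtrsim2^i|J|$. So Lemma 5 gives, in the summable case,
$$t(J)\le C_\varepsilon|J|^{-\varepsilon}\quad\text{for every }\varepsilon>0. \tag{12}$$
In the exponential case, the product of the factors $e^{\lambda k_i}$ over near steps is at most $\|I\|/|J|$. Hence
$$t(J)\lesssim\log(2/|J|). \tag{13}$$

### 5.4 Shrinking of cylinders

We first show that there is no interval $W$ on which all iterates of $f$ are defined. Suppose there is one. Applying §5.3 repeatedly, every such interval satisfies
$$\limsup_n|f^nW|\ge\eta. \tag{14}$$
So two iterates $f^jW$ and $f^{j+m}W$ overlap. Then $U=\bigcup_{i\ge0}f^{j+im}W$ is an interval on which all iterates are defined, and $f^{2m}:U\to U$ is increasing.

If $f^{2m}$ is the identity on $U$, a short subinterval of $U$ violates (14). Otherwise take $x\in U$ with $f^{2m}x\neq x$. The open interval between $x$ and $f^{2m}x$ has disjoint $f^{2m}$-iterates, so their lengths tend to zero. The branches of $f$ are uniformly continuous, so the lengths of all its $f$-iterates tend to zero. This also violates (14).

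It follows that $s_{N_0}<\eta$ for some $N_0$. Otherwise there would be a nested sequence of $n$-cylinders of length at least $\eta$, and their intersection would contain such an interval $W$.

Let $Z$ be an $n$-cylinder. If $t(Z)<n$, then $f^{t(Z)}Z$ has length at least $\eta$ and lies in an $(n-t(Z))$-cylinder. So in all cases $n\le t(Z)+N_0$.

By (12), $s_n$ decays superpolynomially. In the exponential case, (13) shows that it decays exponentially. The remaining statements of Theorem B follow from (3) and Young's theorem. ∎

## 6. Proof of Theorem C

Put $L=a\ell>1$, $I=[0,4]$ and $\mathcal C=\{\frac13,\frac23,2,3\}$. Define
$$f(x)=\begin{cases}3x,&0\le x<\frac13,\\ 3+(3x-1)^a,&\frac13<x<\frac23,\\ 3x-2,&\frac23<x<2,\\ v+(1-v)|x-3|^\ell,&2<x\le4,\ x\ne3.\end{cases}$$

The point $v<\frac13$ lies in the middle-thirds Cantor set. Its ternary expansion is the concatenation of the blocks $(02)^{p_k}\,0\,2^{q_k}$ for $k\ge1$, where $p_k\ge1$ and $q_k\ge2$. Let $n_k$ be the position of the digit 0 that precedes $2^{q_k}$. We choose $q_k$ large in terms of $n_k$, as specified below. We then choose $p_{k+1}$ so that $n_{k+1}\ge kq_k$.

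The map is balanced. Its critical point is 3 and its only singular side is $\frac13^+$. Every other side is mapped to $0$, $1$, $4$ or $v$, and $f(4)=1$. So $D_n(c)\asymp3^n$ for these sides.

**The return map.** Give $Y=(\frac13,\frac23)$ the coordinate $y=3x-1$. Then $f^2(x)=v+(1-v)y^L$. A gap $(u,u+3^{-n})$ of the Cantor set is mapped affinely onto $Y$ by $f^{n-1}$.

So the first return map $g$ to $Y$ has one branch for each gap to the right of $v$. This branch has return time $n+1$ and is given by
$$g(y)=Ay^L-B,\qquad A=(1-v)3^n,\qquad B=3^n(u-v)>0.$$
It is increasing, convex and onto $(0,1)$. Also,
$$y\,g'(y)=L\,(g(y)+B). \tag{15}$$

The ternary digits of $u$ from position $n$ onwards are $0222\ldots$. So $B\ge\frac19$ unless $v$ shares the first $n+2$ digits of $u$. This happens for exactly one gap with $n=n_k$ for each $k$, and for no other gap. We call the corresponding branch the $k$-th *special* branch. Its constants $A_k,B_k$ satisfy
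$$\tfrac23\,3^{n_k}\le A_k\le3^{n_k},\qquad 3^{-q_k-1}\le B_k\le3^{-q_k}.$$

**Condition (E1).** Suppose $y\ge\delta$. By (15),
$$\frac{y\,g'(y)}{g(y)}\ge\max(L,\,LA\delta^L)\ge e^{\lambda_\delta(n+1)}$$
for some $\lambda_\delta>0$. These inequalities telescope along successive returns. Before the first visit to $Y$, and after the last, all but boundedly many steps have slope 3. This proves (E1).

**Condition (N).** An infinite orbit that visits $Y$ finitely often ends in the Cantor set, where the slope is 3. Otherwise, let $y_i=g^i(y_0)$, and let $B(y_i)$ be the constant of the branch containing $y_i$. By (15),
$$(g^i)'(y_0)\ge L^iB(y_{i-1}).$$
This is unbounded unless $B(y_i)\to0$.

If $B(y_i)\to0$, the orbit eventually uses only special branches, with indices $k(i)\to\infty$. For infinitely many $i$ we have $k(i)>k:=k(i-1)$. For these $i$,
$$(g^i)'(y_0)\ge3^{-q_k-1},\qquad y_i^L\le3^{1-n_{k+1}}\le3^{1-kq_k}.$$
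So $(g^i)'(y_0)\,y_i^{-\varepsilon}$ is unbounded for every $\varepsilon>0$. This proves (N).

**The choice of $q_k$.** Put
$$w_k=(4\cdot3^{n_k})^{-1/(L-1)},\qquad W_k=(w_k/2,w_k),\qquad N_k=\lceil k/|W_k|\rceil.$$
On $(0,w_k]$ we have $0<A_ky^L\le y/4$. Choose $q_k$ so large that the first $N_k$ iterates of $W_k$ under $y\mapsto A_ky^L-B_k$ remain positive. The bounds on $A_k$ and $B_k$ allow this choice to be made independently of the later digits of $v$. These iterates are then the intervals $g^jW_k$, and they are pairwise disjoint.

**There is no acip.** Almost every point of $I$ enters $Y$. So an acip for $f$ would induce an acip $\nu$ for $g$. Choose $\varepsilon_1>0$ with $\nu((\varepsilon_1,1))\ge\frac12$. By invariance and absolute continuity, there is $\varepsilon_2>0$ with $|g^{-n}(\varepsilon_1,1)|\ge\varepsilon_2$ for all $n$.

The inverse branches of $g$ are increasing, concave and defined on all of $(0,1)$. So the density of $g^n_*\mathrm{Leb}$ is nonincreasing. It is therefore at least $\varepsilon_2$ on $(0,\varepsilon_1)$.

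For large $k$ we have $W_k\subset(0,\varepsilon_1)$, and then
$$1\ge\sum_{j<N_k}\big|g^{-N_k}(g^jW_k)\big|\ge\sum_{j<N_k}\big|g^{-(N_k-j)}W_k\big|\ge\varepsilon_2N_k|W_k|\ge\varepsilon_2k.$$
This is impossible.

**The unbalanced example.** Take the map of $[0,1]$ that equals $f^2$ on $Y$ and $f$ elsewhere. Its orders at $\frac13^-$ and $\frac13^+$ are $1$ and $L$. Every side is mapped to $0$, $1$ or $v$. Its return map to $Y$ is again $g$, so the same proofs apply. ∎

**Remark.** Take instead $\frac12<a\ell<1$ in the formula for $f$. Then $|Df^2|\ge2a\ell>1$ on $Y$, so (N) holds. Theorem B(a) applies for every choice of $p_k$ and $q_k$. Thus Theorem B covers maps whose critical orbit approaches $\mathcal C$ faster than any prescribed rate along a subsequence.

## 7. Proof of Theorem D

We blow up a backward orbit of an interval exchange, in the manner of Denjoy and of Camelier–Gutierrez [CG]. We then map the last inserted interval onto the whole space.

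**Construction.** By Keane [K], there is a minimal interval exchange $T$ of $[0,1)$ with two distinct ergodic invariant probabilities $\nu_0$ and $\nu_1$. By minimality, both are non-atomic and have full support. Choose a step function $\varphi$ with
$$\int\varphi\,d\nu_0<0<\int\varphi\,d\nu_1 .$$
Let $S$ consist of $0$ and the discontinuities of $T$ and $\varphi$.

Choose a $\nu_1$-typical point $x_0$ and put $x_n=T^{-n}x_0$. The sequence $(x_n)$ is dense and avoids $S$, and $\frac1n\sum_{i=1}^n\varphi(x_i)\to\int\varphi\,d\nu_1$. So the weights
$$p_n=p_0\exp\Big(-\sum_{i=1}^n\varphi(x_i)\Big)$$
decay exponentially. Choose $p_0$ so that $\sum_{n\ge0}p_n=1$. Define
$$h(x)=\sum_{x_n<x}p_n,\qquad V_n=\big(h(x_n),\,h(x_n)+p_n\big).$$
The function $h$ is strictly increasing. The intervals $V_n$ are disjoint and have total length 1. Between any two of them lies a third.

Let $U$ be a component of $(0,1)\setminus(S\cup\{x_0\})$. On $U$, the map $T$ is a translation and $\varphi$ is constant. Moreover, $T$ maps the points $x_n$ in $U$ bijectively onto those in $TU$, and multiplies their weights by $e^{\varphi(U)}$.

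So there is an affine map $f$ of slope $e^{\varphi(U)}$ on $\hat U=(\inf h(U),\sup h(U))$ such that $f\circ h=h\circ T$ on $U$. It maps $V_n$ onto $V_{n-1}$ whenever $x_n\in U$.

The intervals $\hat U$ and $V_0$ partition $[0,1]$ up to a finite set $\mathcal C$. Complete the definition by letting $f$ map $V_0$ affinely and increasingly onto $(0,1)$. Then $f^{n+1}$ maps $V_n$ affinely onto $(0,1)$, with slope $1/p_n\ge1/\max_jp_j>1$.

**Exactness and mixing.** An open interval contained in a single $V_n$ is expanded by a definite factor under $f^{n+1}$. So every interval has an iterate that meets two of the $V_n$, and hence contains a third. Thus $f$ is exact. Its entropy is positive because $f(V_0)\supset V_0\cup V_1$ and $f(V_1)=V_0$.

The first return map to $V_0$ has full affine branches, of length $p_0p_n$ and return time $n+1$. It is an induced Markov map with exponential tails. By §4, conditions 1–3 of Theorem A hold.

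**The exceptional measure.** The measure $\mu_0=h_*\nu_0$ is $f$-invariant, ergodic and non-atomic. Its exponent is
$$\int\log Df\,d\mu_0=\int\varphi\,d\nu_0<0.$$

Consider a periodic orbit that avoids $\mathcal C$. The monotone left inverse of $h$ semiconjugates $f$ to $T$ on the intervals $\hat U$, and $T$ has no periodic points. So the orbit meets $V_0$. Its multiplier is then a product of numbers $1/p_n$, and its exponent is positive.

However $f$ is defined on $\mathcal C$, only finitely many periodic orbits meet $\mathcal C$. Since $\mu_0$ is non-atomic, a sequence of periodic measures converging to $\mu_0$ would eventually avoid these orbits. The function $\log Df$ is bounded and is continuous $\mu_0$-almost everywhere. So such convergence would give $\int\log Df\,d\mu_0\ge0$, a contradiction. ∎
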